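\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\EE{\mathbf{E}}
\def\eps{\varepsilon}
\def\cH{\mathcal{H}}

\begin{document}
\title{\bf Anomalous advance of combustion fronts with general initial conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the position and the shape at large time of the solutions of $u_t=\Delta u+f(u)$ in $\R^N$, with $f$ of ignition type, when the initial temperature ahead of the front keeps oscillating. We first show that the position is given, up to a small error, by an explicit Feynman--Kac formula. We then choose the initial temperature independently in the cells of a lattice. Almost surely, the solution runs ahead of the travelling front associated with the mean temperature. The advance is asymptotic to a positive constant times $t^{1/3}$ if $N=2$ and to a positive constant times $\ln t$ if $N=3$, while it is $o(\ln t)$ if $N\ge4$. The constants are deterministic and involve only the mean and the variance of the data. In dimension three the constant is explicit for weak disorder, and it undergoes a phase transition. We also prove convergence in profile when $N\ge3$.
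\end{abstract}

\section{Introduction}

We investigate the Cauchy problem
\begin{equation}\label{eq}
u_t=\Delta u+f(u),\quad t>0,\ z=(x,y)\in\R\times\R^d,\qquad u(0,\cdot)=u_0,
\end{equation}
in dimension $N=d+1$. The function $f\in C^2([0,1])$ is of combustion type: for some $\theta\in(0,1)$,
$$f=0\ \hbox{ on }[0,\theta]\cup\{1\},\qquad f>0\ \hbox{ on }(\theta,1),\qquad f'(1)<0.$$
For each $\gamma\in[0,\theta)$ there are a unique speed $c=c_\gamma>0$, increasing with $\gamma$, and a unique profile $\varphi$ such that
$$\varphi''+c\varphi'+f(\varphi)=0,\qquad\varphi'<0,\qquad\varphi(-\infty)=1,\quad\varphi(0)=\theta,\quad\varphi(+\infty)=\gamma,$$
see \cite{bn,ka}. The initial condition $u_0:\R^N\to[0,1]$ is measurable and front-like, in the sense that
\begin{equation}\label{data}
u_0\ge\theta+\delta_0\ \hbox{ for }x\le-C_0,\qquad|u_0-w_0|\le C_0\,e^{-\delta_0x}\ \hbox{ in }\R^N,
\end{equation}
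where $\delta_0>0$, $C_0\ge1$ and $w_0:\R^N\to[0,\theta]$. The function $w_0$ is the temperature of the unburnt medium. It need not have a limit at infinity.

Given $\lambda\in(\theta,1)$, we write $x_\lambda(t,y)$ for any real number such that $u(t,x_\lambda(t,y),y)=\lambda$. Such numbers exist for large $t$, and our estimates hold uniformly over all choices. We say that $u$ \emph{converges in profile} if
\begin{equation}\label{profile}
u\big(t+t',x_\lambda(t,y)+x',y+y'\big)\longrightarrow\varphi\big(x'-ct'+\varphi^{-1}(\lambda)\big)\quad\hbox{as }t\to+\infty,
\end{equation}
locally uniformly in $(t',x',y')$.

When $w_0$ is constant, convergence to a shift of the front is classical on the line and in cylinders \cite{ka,ro}, and Zlato\v s \cite{zl} extended it to heterogeneous media. Our starting point is the paper of Hamel and Sire \cite{hs}, who dropped the assumption of a limit at infinity. In periodic cylinders, they bounded the spreading speeds in terms of the solution of the linear equation with the same data. They showed that asymptotically periodic data spread at the speed $c_\gamma$ associated with their average $\gamma$, and they built solutions which have no speed. They left open what happens beyond the speed. Does $x_\lambda-ct$ converge, or at least remain bounded? Does $u$ converge in profile? They conjectured that $x_\lambda-ct$ converges when the data are exponentially close to a periodic function.

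Data which oscillate around $\theta$ were later studied in \cite{gh}. For bistable reactions the state ahead of the front is attracting, so that only the initial shape of the interface matters. This shape is then governed by a curvature flow or by a viscous Hamilton--Jacobi equation \cite{dv,mn,rr}. For random \emph{reaction terms}, we refer to \cite{no} in dimension one and to \cite{zz} in higher dimensions. To our knowledge, no correction to the position $ct$ has been identified for \eqref{eq} when $N\ge2$ and $w_0$ is oscillatory.

We take up the two questions above for the homogeneous equation in any dimension. Let us fix $\gamma\in[0,\theta)$ and set
$$b(t,\cdot)=e^{t\Delta}w_0-\gamma,\qquad a=c^2(\theta-\gamma)\Big(\int_\R\varphi'(s)^2e^{cs}ds\Big)^{-1}>0.$$
The number $a$ is the derivative of $c_\gamma$ with respect to $\gamma$, but only the formula will be used. Let $B$ be a standard Brownian motion in $\R^d$ and let $\EE_{t,y}$ denote the expectation over the backward path $Y_r=y+\sqrt2B_{t-r}$, $0\le r\le t$. We define
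\begin{equation}\label{defh}
h(t,y)=\frac2c\ln\EE_{t,y}\exp\Big(\frac{ac}2\int_0^tb(r,cr,Y_r)\,dr\Big).
\end{equation}
This is the solution of $h_t=\Delta h+\frac c2|\nabla h|^2+a\,b(t,ct,y)$ with $h(0,\cdot)=0$. Our first theorem locates the front whenever the heat flow averages $w_0$ at some algebraic rate.

\begin{theo}\label{th1}
Assume \eqref{data} and $\|b(t,\cdot)\|_\infty=O(t^{-\beta})$ for some $\beta\in(0,1)$. Then, as $t\to+\infty$ and uniformly in $y\in\R^d$,
$$x_\lambda(t,y)=ct+h(t,y)+\begin{cases}O(1)&\hbox{if }\beta>1/2,\\O(t^{1-2\beta}\ln^5t)&\hbox{if }\beta\le1/2.\end{cases}$$
If $\beta>1/2$, then $u$ converges in profile, uniformly in $y$.
\end{theo}

If $w_0$ is periodic with average $\gamma$, then $b$ decays exponentially. Thus $x_\lambda-ct$ is bounded and $u$ converges in profile. Our main result shows that a typical initial condition behaves very differently. Assume that
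\begin{equation}\label{random}
w_0=\gamma+\xi_j\ \hbox{ in }Q_j=j+[0,1)^N,\qquad j\in\Z^N,
\end{equation}
where the $\xi_j$ are independent random variables with values in $[-\gamma,\theta-\gamma]$, with mean $0$ and with variance $\sigma^2>0$. Other mesh sizes reduce to this one by rescaling $f$. We set
$$\mu=\frac{a\sigma\sqrt c}2 .$$

\begin{theo}\label{th2}
There are a universal constant $K\in(0,+\infty)$ and a universal convex function $\Lambda:(0,+\infty)\to(0,+\infty)$ with the following property. Under \eqref{data} and \eqref{random}, almost surely, as $t\to+\infty$ and uniformly in $|y|\le\sqrt t$,
$$x_\lambda(t,y)-ct=\begin{cases}\Big(\dfrac{6K}c\,\mu^{4/3}+o(1)\Big)\,t^{1/3}&\hbox{if }N=2,\\[8pt]\Big(\dfrac2c\,\Lambda(\mu)+o(1)\Big)\ln t&\hbox{if }N=3,\\[8pt]O\big((\ln t)^{3/4}\big)&\hbox{if }N\ge4.\end{cases}$$
If $N\ge3$, then $u$ almost surely converges in profile, uniformly in $|y|\le\sqrt t$. Finally,
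\begin{equation}\label{Lambda}
\Lambda(\mu)=\frac{\mu^2}{16\pi}\ \hbox{ if }\mu^2\le8\pi,\qquad\Lambda(\mu)=O(\mu^{4/3})\ \hbox{ as }\mu\to+\infty.
\end{equation}
\end{theo}

No parameter is assumed to be small. In the two physical dimensions, $x_\lambda-ct$ is almost surely unbounded, although the equation is homogeneous and the fluctuations of the data have mean zero and are damped by diffusion. In dimension three, and if $ca^2\sigma^2\le32\pi$, the result reads
$$x_\lambda(t,y)=ct+\frac{a^2\sigma^2}{32\pi}\ln t+o(\ln t).$$
By \eqref{Lambda}, this formula fails for strong disorder and $\Lambda$ is not analytic. This is reminiscent of the freezing transition of polymers on trees \cite{ds}. Both regimes occur, since replacing $f$ with $L^2f$ multiplies $\mu$ by $L^{3/2}$.

The exponents can be guessed as follows. At time $t$, the front meets temperature fluctuations of size $\eps=t^{-N/4}$ and of correlation length $\sqrt t$. Kerstein and Ashurst \cite{kea} predicted that weak random fluctuations of size $\eps$ raise the speed of a thin front by an amount of order $\eps^{4/3}$, and Mayo and Kerstein \cite{mk} related the prefactor to a directed polymer at zero temperature. Here the gain in speed would be $t^{-N/3}$, which is integrable exactly when $N>3$. Theorem~\ref{th2} makes this mechanism rigorous for \eqref{eq}. The constants $K$ and $\Lambda(\mu)$ are free energies of Gaussian polymers, defined in Section~\ref{gauss}. Small diffusivity bounds for such free energies go back to \cite{cm}.

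Let us also say what is not proved here. Convergence in profile for random data remains open when $N=2$, and so does the convergence of $x_\lambda-ct$, which we expect, when $N\ge4$. We do not treat periodic coefficients.

\section{General estimates}

This section is deterministic. In Subsection~\ref{s21} we state a quantitative estimate and a Liouville type lemma, and we deduce Theorem~\ref{th1}. These two tools are proved in Subsections~\ref{s22} and~\ref{s23}.

The letter $C$ stands for constants depending only on $N,f,\gamma,\beta,C_0,\delta_0$. We extend $f$ to a $C^2$ function on $\R$ which has bounded derivatives and vanishes on $(-\infty,0]$. Let $c_0\le c$ be the speed associated with $\gamma=0$. We fix $0<\delta<\min(\delta_0,c_0/4)$ and set $\omega(s)=(1+e^{\delta s})^{-1}$. Then $|\omega'|+|\omega''|\le C\omega$ and $-c\omega'-\omega''\ge\delta(c-\delta)\omega(1-\omega)$. Hence there are $\kappa>0$ and $\eta\in(0,1-\theta)$ such that
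\begin{equation}\label{damp}
-c\omega'-\omega''\ge3\kappa\,\omega\,\mathbf 1_{\{s\ge0\}},\qquad f'\le-3\kappa\ \hbox{ on }[1-\eta,1+\eta].
\end{equation}
The function $v=\gamma+b$ solves the heat equation and satisfies $f(v)=0$. Since $f$ is Lipschitz and nonnegative on $[0,1]$, the maximum principle gives the first of the estimates
\begin{equation}\label{rough}
v-Ce^{\delta^2t-\delta x}\le u\le v+Ce^{Ct-\delta x},\qquad\lim_{t\to+\infty}\ \inf_{x\le c_0t/2,\ y\in\R^d}u(t,x,y)=1.
\end{equation}
For the second one, compare $u$ with a one-dimensional solution whose initial value equals $\theta+\delta_0$ near $-\infty$ and $0$ on $[-C_0,+\infty)$. This solution spreads at the speed $c_0$ by \cite[Theorem~1.3]{hs}. In particular, the rate of convergence does not depend on $w_0$.

\subsection{Proof of Theorem~\ref{th1}}\label{s21}

\begin{prop}\label{main}
Assume \eqref{data} and $\|b(t,\cdot)\|_\infty\le\varrho(t):=Mt^{-\beta}$ for $t\ge1$, where $M\ge1$ and $0<\beta<1$.  Set
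$$m(t)=\varrho(t)^{1/2}\ln t,\qquad\Sigma(t)=t_0+\int_{t_0}^t\big(m(r)^4+m(r)^2r^{-1/2}\big)dr.$$
There is $C$, independent of $M$ and $t_0$, such that if $t_0\ge C$ and $m(t_0)\le1/C$, then for $t\ge Ct_0$,
\begin{equation}\label{trap}
\varphi(x-ct-h+C\Sigma)-Cm^2\le u\le\varphi(x-ct-h-C\Sigma)+Cm^2\quad\hbox{in }\R^N.
\end{equation}
Moreover $|h(t',y')-h(t,y)|\le Ct_0$ if $t\ge Ct_0$ and $|t'-t|,\,|y'-y|\le1/m(t)$.
\end{prop}

\begin{lem}\label{slide}
Let $R_n\to+\infty$ and $0\le G_n=o(\ln R_n)$. Let $0\le u_n\le1$ solve $u_t=\Delta u+f(u)$ in $\{|t|\le R_n,\ |y|\le R_n,\ x\in\R\}$ and satisfy there
$$\varphi(x-ct+G_n)-R_n^{-1}\le u_n\le\varphi(x-ct-G_n)+R_n^{-1}.$$
If $u_n(0,x_n,0)\to\lambda\in(\theta,1)$, then $u_n(t,x_n+x,y)\to\varphi(x-ct+\varphi^{-1}(\lambda))$ locally uniformly.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{th1}]
Apply Proposition~\ref{main} with a fixed large $t_0$. Then $\Sigma$ is bounded if $\beta>1/2$, and $\Sigma(t)=O(t^{1-2\beta}\ln^5t)$ otherwise. Thus \eqref{trap} gives the position. Let now $\beta>1/2$, $t_n\to+\infty$ and $y_n\in\R^d$. The translates of $u$ by $(t_n,\,ct_n+h(t_n,y_n),\,y_n)$ satisfy the assumptions of Lemma~\ref{slide}, with $R_n=1/m(t_n)$ and $G_n$ bounded. This gives \eqref{profile}.
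\end{proof}

\subsection{Proof of Proposition~\ref{main}}\label{s22}

For large $t_0$, the function $m$ is decreasing on $[t_0,+\infty)$, and $m(t)^2\ge\varrho(t)\ge1/t$. The smoothing property of the heat equation gives
\begin{equation}\label{db}
\|\partial_t^i\nabla^jb(t,\cdot)\|_\infty\le C_{i,j}\,\varrho(t)\,t^{-i-j/2}\qquad(t\ge2).
\end{equation}

\subsubsection*{Bounds for the Hamilton--Jacobi equation}

Let $0\le\vartheta\le1$ be smooth, with $\vartheta=0$ on $(-\infty,1]$ and $\vartheta=1$ on $[2,+\infty)$. Set $V(r,y)=\vartheta(r/t_0)\,b(r,cr,y)$ and let $g$ solve
$$g_r=\Delta g+\tfrac c2|\nabla g|^2+aV,\qquad g=0\ \hbox{ for }r\le t_0.$$
By comparison, $|g-h|\le2at_0$ and $|g|\le Cr\varrho(r)$. We claim that
\begin{equation}\label{dg}
|\nabla^jg|\le C_j\,m(r)^j\ \ (j\ge1),\qquad|D^jg_r|\le C_j\,m(r)^{2+j}\ \ (j\ge0)\qquad\hbox{for }r\ge2t_0,
\end{equation}
where $D$ is the gradient in $(r,y)$. The last assertion of the proposition follows from \eqref{dg}.

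We use a dyadic argument, in the spirit of the velocity bounds of \cite{kks}. The operator $\mathcal S_s\phi=\frac2c\ln(e^{s\Delta}e^{c\phi/2})$ is a contraction in $L^\infty$, and $\nabla^2\mathcal S_s\phi\ge-(cs)^{-1}I$. Fix $r\ge t_0$ and set $g^s=\mathcal S_s(g(r-s,\cdot))$ for $0<s\le r$. Then $g^r=0$ and, since $\beta<1$,
$$\|g^s-g(r,\cdot)\|_\infty\le a\int_{r-s}^r\varrho\le Cs\varrho(r).$$
Let $L_s$ be the Lipschitz constant of $g^s$. Moving from $y$ by a distance $\ell$ in the direction of $\nabla g^{s/2}(y)$, we get
$$\ell\,|\nabla g^{s/2}(y)|-\frac{\ell^2}{cs}\le\ell L_s+Cs\varrho(r).$$
The choice $\ell=s\varrho(r)^{1/2}$ yields $L_{s/2}\le L_s+C\varrho(r)^{1/2}$. After $O(\ln r)$ steps we reach some $s\le1$ with $L_s\le Cm(r)$. Therefore
$$|g(r,y)-g(r,y')|\le C+Cm(r)|y-y'|.$$
Applying $\mathcal S_s$, we deduce that $|g(r+s,y)-g(r,y)|\le C$ for $0\le s\le Cm(r)^{-2}$.

Thus, if $r\ge2t_0$, the oscillation of $g$ is bounded on the backward parabolic cylinder of radius $1/m(r)$ with top $(r,y)$. On this cylinder, $Z=e^{c(g-g(r,y))/2}$ lies between two positive constants and solves $Z_r=\Delta Z+\frac{ac}2VZ$. Moreover $|D^jV|\le C_jm^{2+j}$ by \eqref{db}. Interior gradient estimates, applied to the rescaled equation and to its derivatives in $y$, give the first part of \eqref{dg}. The second part follows by differentiating the equation for $g$, since $m\le1$.

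\subsubsection*{The approximate position}

We regard $x/c$, rather than $t$, as the time variable of $g$. This is essential for $N=2$, because $b$ varies much more slowly in $t$ than in $x$. Since $g_r$ and $g/r$ are small, for $t\ge3t_0$ the relation
$$X=ct+g(X/c,y)$$
defines a unique smooth function $X(t,y)\ge2ct_0$. With $m=m(t)$ and $\varrho=\varrho(t)$, it satisfies
\begin{equation}\label{X0}
|X-ct|\le Ct\varrho,\qquad|X-ct-g(t,y)|\le Ctm^4.
\end{equation}
We have $X_t=c/(1-g_r/c)$ and $\nabla X=\nabla g/(1-g_r/c)$, where $g$ is evaluated at $(X/c,y)$. Differentiating again and using \eqref{dg}, we obtain
\begin{equation}\label{X1}
|\nabla X|\le Cm,\qquad|X_t-c|+|\nabla^2X|\le Cm^2,\qquad|\nabla X_t|+|\nabla^3X|\le Cm^3.
\end{equation}
Also, $X_t-c$, $\Delta X$ and $|\nabla X|^2$ differ from $g_r$, $\Delta g$ and $|\nabla g|^2$ by $O(m^4)$. Hence
\begin{equation}\label{X2}
X_t-\Delta X=c+\tfrac c2|\nabla X|^2+a\,b(X/c,X,y)+O(m^4).
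\end{equation}

\subsubsection*{Sub- and supersolutions}

Let $\mathcal A=\partial_s^2+c\partial_s+f'(\varphi)$, so that $\mathcal A\varphi'=0$. The functions
$$\chi(s)=-\frac s2\,\varphi'(s),\qquad\psi(s)=-a\,\varphi'(s)\int_0^s\frac{e^{-cr}}{\varphi'(r)^2}\int_{-\infty}^re^{cr'}\varphi'(r')^2dr'\,dr$$
satisfy $\mathcal A\chi=-\varphi''-\frac c2\varphi'$ and $\mathcal A\psi=-a\varphi'$. Together with their first two derivatives, they tend to $0$ at $-\infty$. For $s\ge0$ we have $\varphi=\gamma+(\theta-\gamma)e^{-cs}$, and the definition of $a$ gives $\psi=1-e^{-cs}-a(\theta-\gamma)se^{-cs}$. Thus $\chi$, $\psi-1$ and their first two derivatives are $O(\omega)$.

Set $t_1=16ct_0/c_0$. For $t\ge t_1$, let $\zeta(t)$ be a time shift such that
\begin{equation}\label{zeta}
|\zeta'|\le1/2,\qquad4t_0\le t_1+\zeta(t_1)\le C_1t_1,
\end{equation}
where $C_1$ will depend only on $f$ and $\delta$. Then $t+\zeta\ge4t_0$, and $t+\zeta$ is comparable with $t$. We put
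$$\hat X(t,y)=X(t+\zeta(t),y),\qquad s=x-\hat X,\qquad P=|\nabla\hat X|^2,$$
$$u^0=\varphi(s)+b(t,z)\psi(s)+P\chi(s).$$
Write $\mathcal Pu=u_t-\Delta u-f(u)$. For any function $\Phi$ of $s$,
$$(\partial_t-\Delta)\Phi(s)=-(\hat X_t-\Delta\hat X)\Phi'-(1+P)\Phi''.$$
Recall that $b_t=\Delta b$. By \eqref{X1}, $|P_t|+|\Delta P|+|\nabla P\cdot\nabla\hat X|\le Cm^4$. The Taylor remainder $f(u^0)-f(\varphi)-f'(\varphi)(u^0-\varphi)$ is $O(m^4)$ and vanishes for large $s$. Using \eqref{db}, \eqref{X2} and the equations for $\varphi$, $\psi$ and $\chi$, we find
$$\mathcal Pu^0=-c\zeta'\varphi'+a\big(b(t,x,y)-b(\hat X/c,\hat X,y)\big)\varphi'+O\big(m^4+m^2t^{-1/2}+m^2|\zeta'|\big)\,\omega.$$
By \eqref{db} and \eqref{X0}, the difference of the two values of $b$ is at most $C\varrho\,(t^{-1/2}|s|+|\zeta|/t+\varrho)$. Therefore
$$\mathcal Pu^0=c\zeta'|\varphi'|+O\big(\mathcal E+m^2|\zeta'|\big)\,\omega,\qquad\mathcal E=m^4+m^2t^{-1/2}+m^2|\zeta|/t.$$

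We now proceed as Fife and McLeod \cite{fm} and set $u^\pm=u^0\pm q(t)\omega(s)$, with $0<q\le q_0$ small. Fix $A>0$ so large that $u^0$ and $u^\pm$ are below $\theta$ for $s\ge A$ and belong to $[1-\eta,1+\eta]$ for $s\le-A$. By \eqref{damp},
$$\pm\mathcal Pu^\pm\ge\pm c\zeta'|\varphi'|-Cq\mathbf 1_{\{|s|\le A\}}+\big(q'+3\kappa q-C(m^2+|\zeta'|)q-Cm^2|\zeta'|-C\mathcal E\big)\omega.$$
We take $\zeta'=\pm C_2q$, with $C_2$ so large that the first term dominates the second one. We then fix $q_0$ small. If $m(t_0)$ is small enough, we get $\pm\mathcal Pu^\pm\ge(q'+2\kappa q-C_3\mathcal E)\omega$. Hence $u^+$ is a supersolution and $u^-$ is a subsolution, provided that the corresponding pairs $(\zeta,q)$ solve
$$\zeta'=\pm C_2q,\qquad q'=-2\kappa q+C_3\mathcal E,\qquad q(t_1)=q_0.$$
As long as $q\le q_0$, we have $|\zeta'|\le1/2$ and thus $\mathcal E\le Cm^2$, which prevents $q$ from exceeding $q_0$. So $0<q\le q_0$ for all $t\ge t_1$, and $q(t)\le Cm(t)^2$ for $t\ge2t_1$. Moreover $|\zeta(t)|\le Ct_0+C\int_{t_1}^t\mathcal E$. Since $\int_{t_0}^\infty m^2\,dt/t\le C$, Gronwall's lemma gives
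\begin{equation}\label{zetabound}
|\zeta(t)|\le C\Sigma(t).
\end{equation}

\subsubsection*{Comparison at time $t_1$ and conclusion}

For $u^+$ we choose $t_1+\zeta(t_1)=C_1t_1$. At time $t_1$, we have $u^+\ge1$ for $s\le-A'$, where $A'$ depends on $q_0$, and $u^+-v\ge q_0\omega/2$ everywhere. For $s\ge-A'$, the latter quantity is at least $C^{-1}e^{\delta\hat X-\delta x}$, and $\hat X\ge cC_1t_1/2$. By \eqref{rough}, we get $u\le u^+$ if $C_1$ is fixed large enough and $t_0$ is large.

For $u^-$ we choose $t_1+\zeta(t_1)=4t_0$, so that $\hat X(t_1,\cdot)=c_0t_1(1/4+O(\varrho))$. The supremum of $u^-(t_1,\cdot)$ is at most $1-1/C$. Thus $u^-\le u$ for $x\le c_0t_1/2$, by \eqref{rough}. For $x\ge c_0t_1/2$ the variable $s$ is large, and
$$u^--v\le-q_0\omega/2\le-C^{-1}e^{\delta\hat X-\delta x}.$$
Since $\delta<c_0/4$, \eqref{rough} gives $u^-\le u$ there as well.

The comparison principle yields $u^-\le u\le u^+$ for $t\ge t_1$. For $t\ge2t_1$, we have $|u^\pm-\varphi(s)|\le Cm^2$ and $tm(t)^4\le C\Sigma(t)$. Together with \eqref{X0}, \eqref{zetabound} and $|g-h|\le2at_0$, this proves \eqref{trap}.\qed

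\subsection{Proof of Lemma~\ref{slide}}\label{s23}

For bounded $G_n$, the result follows from the Liouville theorem of Berestycki and Hamel \cite{bh}. We make the sliding method quantitative in order to allow $G_n$ to grow.

We drop the index $n$ and write $U(t,s,y)=u(t,s+ct,y)$. Increasing $G$, we may assume that $G\to+\infty$, that $U\ge1-\eta$ for $s\le-G$, and that $U\le\theta$ for $s\ge G$. Fix $\tau\in\R$, $e\in\R^d$ and $\eps>0$. In this proof, constants may depend on them. For $\eps\le\rho\le2G$, set
$$w_\rho(t,s,y)=U(t+\tau,s-\rho,y+e)-U(t,s,y).$$
This function solves $w_t-\Delta w-cw_s=kw$ with $|k|\le\|f'\|_\infty$. Let $\ell=\ln^2R$ and $\mathcal D_r=\{|t|\le r,\ |y|_\infty\le r\}$, with $r\le R/(2N)$. We say that $\rho$ is \emph{good} in $\mathcal D_r$ if, at each point of $\mathcal D_r$ where $w_\rho<0$, the two values of $U$ defining $w_\rho$ are both in $[1-\eta,1]$ or both in $[0,\theta]$. Distinguishing the cases $s\le G$ and $s\ge G$, we see that $\rho=2G$ is good.

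\medskip\noindent\underline{Step 1: if $\rho$ is good in $\mathcal D_r$, then $w_\rho\ge-3/R$ in $\mathcal D_{r-\ell}$.} On the set $\{w_\rho<0\}$ we have $k\le0$, and $k\le-3\kappa$ if moreover $s\le-G$. By \eqref{damp}, the function
$$\bar w=\frac2R+e^{CG}\omega(s+G)\Big(e^{-\kappa(t-t^*+\ell)}+2e^{-\sqrt\kappa\,\ell}\sum_{i=1}^d\cosh\big(\sqrt\kappa\,(y_i-y^*_i)\big)\Big)$$
is a supersolution on this set, for any $(t^*,y^*)$. The assumption of the lemma gives $|w_\rho|\le2/R+e^{CG}\omega(s+G)$. Hence $-w_\rho\le\bar w$ on the parabolic boundary of $\{t^*-\ell\le t\le t^*,\ |y-y^*|_\infty\le\ell\}$, and therefore inside. At $(t^*,y^*)$, we have $\bar w\le3/R$.

\medskip\noindent\underline{Step 2: if $w_\rho\ge-3/R$ in $\mathcal D_r$, then $w_\rho\ge e^{-CG}$ in $\mathcal D_{r-\ell}\cap\{|s|\le3G\}$.} Let $(t,s,y)$ belong to the latter set. Put $J=\lceil2G/\rho\rceil$ and
$$p_j=(t-G-J|\tau|,\,G,\,y)+j(\tau,-\rho,e).$$
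Then $\sum_{j<J}w_\rho(p_j)=U(p_J)-U(p_0)\ge1-\eta-\theta$. Since $\nabla U$ is bounded, $w_\rho\ge1/(CG)$ on a ball of radius $1/(CG)$ around some $p_j$. This point precedes $(t,s,y)$ by a time between $G$ and $CG$, and it lies at a distance at most $CG$.

The function $\tilde w=w_\rho+6/R$ satisfies $\tilde w\ge|w_\rho|$. So it is a nonnegative supersolution of $\partial_t-\Delta-c\partial_s+\|f'\|_\infty$. The Gaussian lower bound for the Dirichlet heat kernel of a ball of radius $CG\ll\ell$ gives $\tilde w(t,s,y)\ge e^{-CG}$. The claim follows because $e^{-CG}=R^{-o(1)}$.

\medskip\noindent\underline{Step 3: iteration.} Let $\rho$ be good in $\mathcal D_r$. By Steps 1 and 2 and the bound on $\nabla U$, we have $w_{\rho'}\ge0$ in $\mathcal D_{r-2\ell}\cap\{|s|\le3G\}$ whenever $\max(\eps,\rho-e^{-CG})\le\rho'\le\rho$. Such a $\rho'$ is good in $\mathcal D_{r-2\ell}$, since the required alternative is automatic for $|s|\ge3G$. After $R^{o(1)}$ iterations we reach $\rho=\eps$. Hence $w_\eps\ge-3/R$ in $\mathcal D_{R/(4N)}$.

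Since $\tau$, $e$ and $\eps$ were arbitrary, any limit of $U_n(t,x_n+s,y)$ is a nonincreasing function $\Phi$ of $s$ alone. It solves $\Phi''+c\Phi'+f(\Phi)=0$ with $\Phi(0)=\lambda\in(\theta,1)$, so that $\Phi(-\infty)=1$. The point $(1,0)$ is a saddle in the phase plane, and therefore $\Phi$ is a shift of $\varphi$.\qed

\section{Random initial conditions}

This section contains the proof of Theorem~\ref{th2}. We assume \eqref{random}, we denote by $\P$ and $\E$ the probability and the expectation over the data, and we write $\Gamma_n(t,\cdot)$ for the heat kernel in $\R^n$.

\subsection{Proof of Theorem~\ref{th2}}

The core of the proof is the following lemma, which is established in Subsection~\ref{s33}. The properties of $K$ and $\Lambda$ are proved in Subsection~\ref{gauss}.

\begin{lem}\label{key}
Almost surely, as $t\to+\infty$ and uniformly in $|y|\le\sqrt t$,
$$\frac c2\,h(t,y)=\begin{cases}(3K\mu^{4/3}+o(1))\,t^{1/3}&\hbox{if }N=2,\\(\Lambda(\mu)+o(1))\ln t&\hbox{if }N=3,\\O((\ln t)^{2/3})&\hbox{if }N\ge4.\end{cases}$$
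\end{lem}

Proposition~\ref{main} does not apply directly, because rare regions prevent $\|b(t,\cdot)\|_\infty$ from decaying. For $T$ a power of $2$, we therefore replace $w_0$ with $\gamma$ outside $\mathcal B=[-T^2,T^2)^N$, and $u_0$ with $\gamma$ in $\{x>0\}\setminus\mathcal B$. This preserves \eqref{data}. We call $u^T$, $b^T$ and $h^T$ the resulting functions. For $t\le3T$ and $|z|\le T^2/2$, Gaussian bounds give
$$|u-u^T|+|b-b^T|\le e^{-T}.$$
For $t\le2T$ and $|y|\le2T$, the path in \eqref{defh} leaves $\{|y|\le T^2/4\}$ with probability at most $e^{-T^2}$, while the exponent is $O(T)$. Thus $|h-h^T|\le1$ there. Note also that $|x_\lambda(t,y)|\le Ct$ by \eqref{rough}.

We claim that, almost surely, for all large $T$,
\begin{equation}\label{bT}
\|b^T(t,\cdot)\|_\infty\le C\sqrt{\ln T}\;t^{-N/4}\qquad\hbox{for all }t\ge1.
\end{equation}
For $t\ge T^8$ this follows from $|b^T|\le CT^{2N}t^{-N/2}$. For smaller $t$ it suffices to consider dyadic times, since the norm is nonincreasing. It also suffices to consider points of a grid of mesh $T^{-3N}$ in $\{|z|\le T^9\}$, since $|\nabla b^T|\le C$ and $b^T$ is negligible outside this ball. At each such point, Hoeffding's inequality and $\|\Gamma_N(t)\|_2^2=Ct^{-N/2}$ show that the bound fails with probability at most $T^{-A}$, where $A$ is as large as we wish if $C$ is large. The Borel--Cantelli lemma gives \eqref{bT}.

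We now apply Proposition~\ref{main} to $u^T$, with $M=C\sqrt{\ln T}$.
\begin{itemize}
\item If $N=2$, we take $\beta=1/2$ and $t_0=(\ln T)^2$. Then $m(t_0)\to0$ and $\Sigma(3T)=O(\ln^6T)$.
\item If $N\ge3$, we take $\beta=3/4$ and $t_0=(\ln T)^{3/4}$. Then $m(t_0)\to0$ and $\Sigma(3T)=O((\ln T)^{3/4})$.
\end{itemize}
For $T\le t\le2T$ and $|y|\le\sqrt t$, it follows that $x_\lambda(t,y)-ct-h(t,y)$ is $O(\ln^6t)$ in the first case and $O((\ln t)^{3/4})$ in the second one. Lemma~\ref{key} then gives the asymptotics of $x_\lambda$.

If $N\ge3$, the translates of $u^T$ satisfy the assumptions of Lemma~\ref{slide}, with $R=1/m(t)\ge T^{1/3}$ and $G=O((\ln T)^{3/4})$. This gives \eqref{profile}.\qed

\subsection{Two Gaussian polymers}\label{gauss}

Let $W$ be a white noise on $\R\times\R^d$, and let $\EE$ denote the expectation over paths. For $S>0$ we define two centred Gaussian processes $\cH$, indexed by continuous paths, and their free energies:
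\begin{align*}
&d=1:&\cH(Y)&=\int_0^S\!\!\int_\R\Gamma_1(1,Y_r-y)\,W(dr,dy),&p_\nu(S)&=\nu\,\E\ln\EE\,e^{\cH(\sqrt{2\nu}B)/\nu},\\
&d=2:&\cH(Y)&=\int_1^{e^S}\!\!\!\int_{\R^2}\Gamma_2(r,Y_r-y)\,W(dr,dy),&\tilde p_\mu(S)&=\E\ln\EE_{e^S,0}\,e^{\mu\cH(Y)}.
\end{align*}
Here $\nu>0$, and $\mu>0$ is a free parameter. We set
$$K=\sup_{\nu,S>0}\frac{p_\nu(S)}S,\qquad\Lambda(\mu)=\sup_{S>0}\frac{\tilde p_\mu(S)}S.$$
We shall often use H\"older's inequality in the form
\begin{equation}\label{holder}
\ln\EE\,e^H\le(1-\eps)\ln\EE\,e^{H'/(1-\eps)}+\eps\ln\EE\,e^{(H-H')/\eps},\qquad0<\eps<1.
\end{equation}

\begin{lem}\label{constants}
We have $0<K<+\infty$, and $p_\nu(S)/S\to K$ as $(\nu,S)\to(0,+\infty)$. The function $\Lambda$ is positive, finite and convex, it satisfies \eqref{Lambda}, and $\tilde p_\mu(S)/S\to\Lambda(\mu)$ as $S\to+\infty$.
\end{lem}

\noindent\underline{Step 1: superadditivity.} By Jensen's inequality, $p_\nu$ and $\tilde p_\mu$ are positive. Cut the time interval in two. The partition function is that of the first piece, times an average over the intermediate position of that of the second piece. Jensen's inequality, independence in time and stationarity in $y$ show that $p_\nu$ is superadditive in $S$. The same holds for $\tilde p_\mu$, because the second model is invariant under $(r,Y)\mapsto(Lr,\sqrt LY)$. Hence both ratios converge to their suprema in $S$. The function $\Lambda$ is convex as a supremum of convex functions, and $\Lambda(\mu)\le\mu^2/(16\pi)$ since
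\begin{equation}\label{annealed}
\E\,e^{\mu\cH(Y)}=\exp\Big(\frac{\mu^2}2\int_1^{e^S}\Gamma_2(2r,0)\,dr\Big)=e^{\mu^2S/(16\pi)}.
\end{equation}

\medskip\noindent\underline{Step 2: monotonicity in the viscosity.} In Steps 2 and 3, we replace $Y_r$ in $\cH$ with its value at the preceding point of a fine time grid. The variance of the resulting error is bounded and tends to $0$ for each path. So the free energies converge as the mesh tends to $0$, by \eqref{holder}, and it suffices to prove estimates which are uniform in the mesh. Now $\cH(Y)=\sum_iG_i(Y_{r_i})$, where the $G_i$ are independent smooth stationary Gaussian fields. In particular, $\cH(\cdot+Y')$ has the same law as $\cH$ for each fixed path $Y'$.

The Bou\'e--Dupuis formula \cite{bd}, which extends by truncation from bounded functionals to functionals of sublinear growth, states that
$$\nu\ln\EE\,e^{\cH(\sqrt{2\nu}B)/\nu}=\Phi_\nu(\cH):=\sup_\phi\ \EE\Big[\cH(\sqrt{2\nu}B+\phi)-\frac14\int|\dot\phi|^2\Big].$$
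The supremum is over adapted $H^1$ paths $\phi$ starting from $0$. When $d=2$, time is read backward from $e^S$. Let $0\le\nu'<\nu$ and write $\sqrt{2\nu}B=\sqrt{2\nu'}B'+Y'$, where $Y'$ is an independent Brownian motion with variance $2(\nu-\nu')$. Given $Y'$, the path $\phi$ is adapted to $B'$. Thus $\Phi_\nu(\cH)\le\EE\,\Phi_{\nu'}(\cH(\cdot+Y'))$, and therefore
$$\E\,\Phi_\nu(\cH)\le\E\,\Phi_{\nu'}(\cH).$$
So $p_\nu(S)$ is nonincreasing in $\nu$. With Step 1, this gives $p_\nu(S)/S\to K$. We also obtain $p_\nu(S)\le\E\,\Phi_0(\cH)$ and $\tilde p_\mu(S)\le\E\,\Phi_0(\mu\cH)$.

\medskip\noindent\underline{Step 3: an upper bound.} We show that in both models, for $\mu\ge1$ and $S$ a positive integer,
\begin{equation}\label{ground}
\E\,\Phi_0(\mu\cH)\le C\mu^{4/3}S.
\end{equation}
This gives $K<+\infty$ and the second part of \eqref{Lambda}. Cut the time interval into $S$ pieces, namely $[i,i+1]$ if $d=1$ and $[e^i,e^{i+1}]$ if $d=2$, and include their endpoints in the grid. Let $\|\phi\|$ be the largest of the sup norms of $\phi$ on these pieces, the $i$-th one being multiplied by $e^{-i/2}$ if $d=2$. Then
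$$\E|\cH(\phi)-\cH(\phi')|^2\le CS\min(1,\|\phi-\phi'\|^2).$$

For $E\ge S$ and $\eps\le1$, the set $\mathcal K_E$ of paths starting from $0$ with $\int|\dot\phi|^2\le E$ is covered by $\exp(C\sqrt{ES}/\eps)$ balls of radius $\eps$. To see this, first choose integers $n_i\ge1$ which bound the energies of the pieces and satisfy $\sum n_i\le2E$. There are at most $(2eE/S)^S\le\exp(C\sqrt{ES})$ choices. Then approximate the pieces one after the other. The starting point of each rescaled piece is known up to $C\eps$ from the previous one. The unit ball of $H^1(0,1)$ has $\eps$-entropy $O(1/\eps)$ in the sup norm \cite{bs}, so the $i$-th piece requires $\exp(C\sqrt{n_i}/\eps)$ choices. Finally $\sum\sqrt{n_i}\le\sqrt{2ES}$.

Dudley's inequality now bounds the $L^2(\P)$ norm of $\sup_{\mathcal K_E}|\cH|$ by $C\sqrt S\,(ES)^{1/4}$. Set $E_j=2^j\mu^{4/3}S$ and $M_j=\mu\sup_{\mathcal K_{E_j}}|\cH|$. Then $\E M_j^2\le C2^{j/2}E_0^2$ and
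$$\Phi_0(\mu\cH)\le M_0+\sum_{j\ge1}(M_j-E_j/8)^+\le M_0+\sum_{j\ge1}2M_j^2/E_j.$$
This proves \eqref{ground}.

\medskip\noindent\underline{Step 4: weak disorder.} Let $d=2$ and $Z=\EE_{e^S,0}\,e^{\mu\cH(Y)}$. With two independent paths $Y$ and $Y'$,
$$\frac{\E Z^2}{(\E Z)^2}=\EE\exp\Big(\mu^2\int_1^{e^S}\Gamma_2(2r,Y_r-Y'_r)\,dr\Big).$$
Given $Y_{r_0}-Y'_{r_0}=y$, the part of the integral over $[1,r_0]$ has expectation $(r_0-1)\Gamma_2(2r_0,y)\le1/(8\pi)$. If $\mu^2<8\pi$, Khas'minskii's lemma bounds the ratio by $(1-\mu^2/8\pi)^{-1}$. By the Paley--Zygmund inequality, $\P(Z\ge\E Z/2)$ is then bounded below uniformly in $S$. The Gaussian Poincar\'e inequality gives ${\rm Var}(\ln Z)\le CS$. Hence $\E\ln Z\ge\ln\E Z-C(1+\sqrt S)$. With \eqref{annealed} and the continuity of $\Lambda$, this proves the first part of \eqref{Lambda}. We refer to \cite{co} for the classical versions of Steps 1 and 4.\qed

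\subsection{Proof of Lemma~\ref{key}}\label{s33}

For $\alpha\in\R$ and $I=[t_1,t_2]$ with $1\le t_1<t_2\le t$, we set
$$F_\alpha(t,y;I)=\ln\EE_{t,y}\,e^{\alpha H_I(Y)},\qquad H_I(Y)=\int_Ib(r,cr,Y_r)\,dr,\qquad S_I=\int_Ir^{-d/2}dr.$$
Constants may now depend on $\alpha$. Since $|b|\le1$,
\begin{equation}\label{hF}
\tfrac c2\,h(t,y)=F_{ac/2}(t,y;[t_1,t])+O(t_1).
\end{equation}
Since $|b_t|+|\nabla b|\le Cr^{-1/2}$ at times $r\ge1$, the function $F_\alpha(t,y;[t_1,t])$ is Lipschitz in $(t,y)$ with constant $C\sqrt t$. To bound it on a region of polynomial size, it is therefore enough to do so on a grid with polynomially many points.

\subsubsection*{Concentration}

We have $H_I(Y)=\sum_j\xi_jk_j$, where $k_j=\int_{Q_j}k$ and
$$k(x,y')=\int_I\Gamma_1(r,cr-x)\,\Gamma_d(r,Y_r-y')\,dr.$$
We shall use the classical identity
\begin{equation}\label{green}
\int_0^\infty\Gamma_1(r,cr-x)\,dr=c^{-1}e^{c\min(x,0)}.
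\end{equation}
Together with the semigroup property and $-\Delta\Gamma_N(r,\cdot)\le\frac N{2r}\Gamma_N(r,\cdot)$, it gives, for every path,
\begin{equation}\label{kbounds}
0\le k\le Ct_1^{-d/2},\qquad\|k\|_2^2\le CS_I,\qquad\|\nabla k\|_2^2\le C.
\end{equation}
By the inequalities of Jensen and Hoeffding, $0\le\E F_\alpha\le CS_I$. Moreover, $F_\alpha$ is a convex function of $(\xi_j)$, which is Lipschitz in $\ell^2$ with constant $C\sqrt{S_I}$. Talagrand's inequality for convex Lipschitz functions of independent bounded variables \cite[Chapter~4]{le} yields
\begin{equation}\label{conc}
\P\big(|F_\alpha-\E F_\alpha|\ge\rho\big)\le C\,e^{-\rho^2/(CS_I)}.
\end{equation}
If $N\ge4$, then $S_{[1,t]}\le C$. In this case, Lemma~\ref{key} follows from \eqref{hF}, \eqref{conc} and the Borel--Cantelli lemma.

\subsubsection*{The expected free energy}

\begin{lem}\label{mean}
Let $\alpha>0$, $\mu_\alpha=\alpha\sigma/\sqrt c$ and $t_1\to+\infty$. The following holds uniformly in $y$.
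\begin{itemize}
\item[\rm(i)] If $d=1$ and $t_1^{7/8}\le|I|\le3t_1^{7/8}$, then $\E F_\alpha(t_2,y;I)\sim K\mu_\alpha^{4/3}\,t_1^{-2/3}|I|$.
\item[\rm(ii)] If $d=2$ and $t_2/t_1\to+\infty$, then $\E F_\alpha(t_2,y;I)\sim\Lambda(\mu_\alpha)\ln(t_2/t_1)$.
\end{itemize}
\end{lem}

\noindent\underline{Step 1: passing to Gaussian variables.} We interpolate as in \cite{ch}. Let $g_j$ be independent standard Gaussian variables, and evaluate $F=F_\alpha$ at $\sqrt s\,\xi+\sqrt{1-s}\,\sigma g$. By approximation, we may assume that only finitely many variables are present. Gaussian integration by parts gives
$$\frac d{ds}\E F=\frac12\sum_j\big(s^{-1/2}\,\E[\xi_j\partial_jF]-\sigma^2\,\E[\partial_j^2F]\big).$$
By a Taylor expansion in $\xi_j$, the $j$-th term is at most $C\,\E\sup_{|\xi_j|\le1}|\partial_j^3F|$ in absolute value. Now $\partial_j^3F$ is the third cumulant of $\alpha k_j$ under the Gibbs measure $\langle\cdot\rangle$ on paths. Changing $\xi_j$ within $[-1,1]$ changes this measure by a bounded factor. Hence, by \eqref{kbounds},
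$$\Big|\frac d{ds}\E F\Big|\le C\,\E\Big\langle\sum_jk_j^3\Big\rangle\le Ct_1^{-d/2}S_I.$$
This is negligible in both cases. We may thus replace $H_I$ with $\bar H=\sigma\int\bar k\,dW$, where $\bar k=k_j$ on $Q_j$. By Poincar\'e's inequality and \eqref{kbounds}, $\|\bar k-k\|_2\le C$.

\medskip\noindent\underline{Step 2: passing to a noise which is white in time.} Let $\phi_r=\mathbf 1_I(r)\,\Gamma_d(r,Y_r-\cdot)\in L^2(\R^d)$ and $k^0(c\rho,\cdot)=c^{-1}\phi_\rho$. By \eqref{green}, the measure $c\,\Gamma_1(r,c(r-\rho))\,dr$ on $(0,+\infty)$ has mass $1$ if $\rho\ge0$ and mass less than $1$ otherwise. Jensen's inequality gives
$$\|k-k^0\|_2^2\le\int_\R\int_0^\infty\Gamma_1(r,c(r-\rho))\,\|\phi_r-\phi_\rho\|_2^2\,dr\,d\rho.$$
When one of $r,\rho$ is fixed in $I$, the other one is within a distance of the order of its square root, with exponential tails. Since $\|\phi_r\|_2^2\le Cr^{-d/2}$, the pairs with only one element in $I$ contribute $O(1)$. So do the pairs with $\rho<r/2$. For the remaining pairs,
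$$\|\phi_r-\phi_\rho\|_2^2\le Cr^{-d/2}\big(r^{-2}|r-\rho|^2+r^{-1}|Y_r-Y_\rho|^2\big).$$
Therefore $\|k-k^0\|_2^2\le C+C\Psi$, where
$$\Psi=\int_I\int_Ir^{-d/2-1}\,\Gamma_1(r,c(r-\rho))\,|Y_r-Y_\rho|^2\,d\rho\,dr.$$
In both cases of the lemma, $\EE\Psi\le C\int_Ir^{-(d+1)/2}dr\to0$. As $\Psi$ is a nonnegative quadratic form in a centred Gaussian process, $\EE\,e^{L\Psi}\le(1-2L\,\EE\Psi)^{-1/2}\to1$ for each fixed $L>0$.

If $d=2$, we set $\tilde k=k^0$. If $d=1$, we define $\tilde k$ in the same way as $k^0$, but with $\Gamma_1(t_1,\cdot)$ in place of $\Gamma_1(r,\cdot)$. In that case $\|\tilde k-k^0\|_2^2\le C|I|^3t_1^{-5/2}\le Ct_1^{1/8}$. Let $\tilde H=\sigma\int\tilde k\,dW$. For fixed $\eps$,
$$0\le\E\ln\EE\,e^{\pm\alpha(\bar H-\tilde H)/\eps}\le\ln\EE\exp\Big(\frac{\alpha^2\sigma^2}{2\eps^2}\|\bar k-\tilde k\|_2^2\Big)\le\begin{cases}C_\eps\,t_1^{1/8}&\hbox{if }d=1,\\C_\eps&\hbox{if }d=2.\end{cases}$$
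These errors are negligible, since $t_1^{-2/3}|I|\ge t_1^{5/24}$ in case (i). The asserted equivalents are continuous in $\alpha$. Using \eqref{holder} in both directions and letting $\eps\to0$, we see that it suffices to prove the lemma for $\tilde H$.

\medskip\noindent\underline{Step 3: scaling.} If $d=2$, the free energy of $\alpha\tilde H$ equals $\tilde p_{\mu_\alpha}(\ln(t_2/t_1))$. If $d=1$, the covariance of $\alpha\tilde H$ is $\mu_\alpha^2\int_I\Gamma_1(2t_1,Y_r-Y'_r)\,dr$. Set $\nu=\mu_\alpha^{-2/3}t_1^{-1/6}$, and rescale space by $\sqrt{t_1}$ and time by $\nu t_1$. Since $\mu_\alpha^2\nu\sqrt{t_1}=\nu^{-2}$, the free energy equals $\nu^{-1}p_\nu(S)$ with $S=|I|/(\nu t_1)$. Here $\nu\to0$, and $S$ is of order $t_1^{1/24}$. Lemma~\ref{constants} concludes the proof in both cases.\qed

\medskip
Note that $\mu_\alpha=\mu$ for $\alpha=ac/2$. We keep this value of $\alpha$ from now on.

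\subsubsection*{Conclusion for $N=2$}

By the Lipschitz bound, it suffices to consider the times $t=\sqrt n$, $n\in\mathbb N$. Cut $[t^{1/4},t]$ into intervals $I_i=[t_i,t_{i+1}]$ as in Lemma~\ref{mean}(i). Since $S_{I_i}\le3t_i^{3/8}$, \eqref{conc} shows that a deviation $t_i^{1/5}=o(t_i^{5/24})$ has probability at most $C\exp(-t^{1/160}/C)$. Hence, almost surely,
$$F_\alpha(t_{i+1},y;I_i)=(1+o(1))\,K\mu^{4/3}t_i^{-2/3}|I_i|\qquad\hbox{as }t\to+\infty,$$
uniformly in $i$ and in $|y|\le t^2$. A path starting from $|y|\le\sqrt t$ leaves $[-t^2,t^2]$ with probability at most $e^{-t^2}$, while $|H_{[t^{1/4},t]}|\le t$. Such paths are thus negligible, and the Markov property at the times $t_i$ gives
$$F_\alpha(t,y;[t^{1/4},t])=(1+o(1))\,K\mu^{4/3}\sum_it_i^{-2/3}|I_i|=(3K\mu^{4/3}+o(1))\,t^{1/3}.$$
By \eqref{hF}, this is the desired result.

\subsubsection*{Conclusion for $N=3$}

Let $T$ run through the powers of $2$ and set $t_1=\sqrt{\ln T}$. We have $S_{[t_1,9T]}\le C\ln T$, so the probability of a deviation $(\ln T)^{2/3}$ in \eqref{conc} is summable in $T$. By Lemma~\ref{mean}(ii), for each fixed $\alpha'>0$, almost surely,
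\begin{equation}\label{two}
F_{\alpha'}(t^*,0;[t_1,t^*])=(\Lambda(\mu_{\alpha'})+o(1))\ln T\qquad\hbox{for }t^*\in\{3T/2,\ 9T\}.
\end{equation}
Since $S_{[T,9T]}\le C$, \eqref{conc} also shows that for each fixed $\alpha'\in\R$, almost surely,
\begin{equation}\label{last}
F_{\alpha'}(t,y;[T,t])=o(\ln T)\qquad\hbox{uniformly in }T<t\le9T,\ |y|\le T.
\end{equation}
Let now $2T\le t\le4T$ and $|y|\le\sqrt t$. Then
$$C^{-1}\Gamma_2(T/2,\cdot)\le\Gamma_2(t-T,\cdot-y)\le C\,\Gamma_2(8T,\cdot),$$
and therefore
$$F_{\alpha'}(3T/2,0;[t_1,T])-C\le F_{\alpha'}(t,y;[t_1,T])\le F_{\alpha'}(9T,0;[t_1,T])+C.$$
We combine this with \eqref{holder} and \eqref{last}, used once to remove the interval $[T,t]$ and once to add the interval $[T,t^*]$. With $L=(1-\eps)^2$, we obtain
\begin{align*}
F_\alpha(t,y;[t_1,t])&\le L\,F_{\alpha/L}(9T,0;[t_1,9T])+o(\ln T),\\
F_\alpha(t,y;[t_1,t])&\ge L^{-1}F_{L\alpha}(3T/2,0;[t_1,3T/2])-o(\ln T).
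\end{align*}
It remains to use \eqref{two}, to let $\eps\to0$ along a sequence, and to recall \eqref{hF} and the continuity of $\Lambda$. This proves Lemma~\ref{key}, and with it Theorem~\ref{th2}.\qed

\end{document}
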